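\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Lag}{\mathbb{L}}
\newcommand{\CO}{\mathcal{CO}^0}
\newcommand{\LM}{\mathcal{LM}}
\newcommand{\mf}{\operatorname{MF}}
\newcommand{\br}{\operatorname{Br}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\tr}{\operatorname{tr}}
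\newcommand{\id}{\mathrm{id}}
\newcommand{\git}{/\!/}

\begin{document}
\title{Homological Mirror Symmetry for Nonabelian Fano Quotients of $\C^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove homological mirror symmetry for the Fano quotient of a vector space by a connected reductive group, provided that the quotient by a maximal torus is smooth. The quilted monotone Fukaya category of the quotient is equivalent to the category of matrix factorizations of a function on $\ft/W$, obtained from Givental's equivariant potential of the vector space. No semisimplicity is assumed. The theorem covers all moduli spaces of representations of acyclic quivers for which the canonical stability condition is coprime.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Homological mirror symmetry identifies the Fukaya category of a toric Fano manifold with the matrix factorizations of a Laurent polynomial \cite{CHL,EL}. Such a manifold is a quotient of a vector space by a torus. The subject of this paper is quotients by nonabelian groups.

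Futaki--Sanda \cite{FS} proved that Givental's equivariant potential $x-\lambda\log x$ is homologically mirror to $\C$ with its circle action. They also showed that treating the equivariant parameters as variables produces the matrix factorizations of a restricted potential \cite[Appendix B]{FS}. This is how the mirror of a toric quotient arises. Teleman \cite{Tel} predicts that, for any group, the equivariant mirror determines the Fukaya category of the quotient; cf.\ \cite[Conjecture 1]{PT}.

For a representation $V$ of a connected reductive group $G$, the prediction is explicit. Let $\chi_1,\dots,\chi_n$ be the weights of $V$ and $2\rho$ the sum of the positive roots. Eliminating the $x_i$ from $\sum_i(x_i-\chi_i(\lambda)\log x_i)$ and adding a sign correction gives
\begin{equation}\label{witten}
F(\lambda)=\sum_{i=1}^n\chi_i(\lambda)\bigl(1-\log\chi_i(\lambda)\bigr)+2\pi\sqrt{-1}\,\rho(\lambda).
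\end{equation}
This is the effective superpotential used by Witten \cite{Wit}; see also \cite{HV,GS}. The mirror of $V\git G$ should be $F$, regarded as a multivalued function on the quotient $\ft/W$ of the Cartan subalgebra by the Weyl group.

Several parts of this picture have been studied. Pomerleano--Teleman \cite{PT} describe the quantum cohomology of monotone quotients, and leave the categorical statement as a conjecture. Lau--Leung--Li \cite{LLL} compare the disc potentials of an invariant Lagrangian and of its quotient. Castronovo \cite{Cas} proved homological mirror symmetry for the Grassmannians $\mathrm{Gr}(k,n)$ with $n$ prime, using a different mirror. Kalashnikov--Moraru--Villacis \cite{KMV} construct Lagrangians in Grassmannians from moment fibers of the abelian quotient; our generators come from the same geometry. We do not know of an earlier categorical theorem for a general nonabelian quotient.

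We prove the following.

\begin{theorem}[Section \ref{sec:hms}, Theorem \ref{main}]\label{intro}
Let $Y=V\git G$ be the quotient at the stability condition $\det V$. Assume that $Y$ is nonempty, that the corresponding quotient by a maximal torus is compact, and that this torus acts freely on its semistable locus. Then there is a quasi-equivalence
\[
\br(F)\simeq D^\pi\F^\#(Y),
\]
where $\br(F)$ is the category of matrix factorizations of $F$ on $\ft/W$ and $\F^\#(Y)$ is the quilted monotone Fukaya category of $Y$.
\end{theorem}

\noindent
The category $\br(F)$ is a finite product indexed by critical points (Definition \ref{def:br}). The critical points may be degenerate, and may lie on root hyperplanes. The theorem applies to Fano quiver moduli, including Kronecker moduli spaces and moduli of points in projective space (\S\ref{examples}). It also shows that the ordinary monotone Fukaya category $D^\pi\F(Y)$ is the product of some of the factors of $\br(F)$ (Corollary \ref{ordinary}).

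The proof uses a Lagrangian correspondence $\Gamma$ from the toric quotient $X$ to $Y$. The manifold $\Gamma$ has only even cohomology, and this determines the endomorphisms of the functor it defines. An algebraic descent theorem (Proposition \ref{descent}) then factors this functor through the pushforward along $\ft\to\ft/W$. A dimension count shows that the new functor is fully faithful. The only holomorphic discs that have to be counted are those of the toric manifold.

Two limitations should be stated. First, our generators are pairs consisting of a moment fiber of $X$ and the correspondence $\Gamma$. Fukaya's work \cite{Fuk}  suggests that they are represented by immersed Lagrangians with bounding cochains. We do not prove this, nor that every factor of $\br(F)$ is reached by an embedded Lagrangian. Second, we do not construct an equivariant Fukaya category of $V$. Teleman's proposal serves only to predict the mirror.

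The paper is arranged as follows. Section \ref{sec:alg} collects facts on functors and Weyl groups. Section \ref{sec:floer} reviews quilted Floer theory and studies $\Gamma$. Section \ref{sec:mf} proves the descent theorem and defines $\br(F)$. Section \ref{sec:hms} contains the main theorem and examples. Appendix A computes the dimension of the Jacobian ring of $F$. Appendix B compares $F$ with the toric potential, keeping track of the Weyl group.
\vspace{5pt}

\noindent{\bf Notations.}\\
$K$ : a compact connected Lie group with complexification $G$.\\
$T$, $N$, $W$ : a maximal torus of $K$, its cocharacter lattice, and the Weyl group.\\
$\ft:=N\otimes\C$, and $\det w$ is the determinant of $w\in W$ on $\ft$.\\
$E\{\varepsilon\}$ : the object $E$ if $\varepsilon=1$, and its shift $E[1]$ if $\varepsilon=-1$.\\
$D^\pi\A$ : the split-closed pretriangulated envelope of $\A$.\\
All cohomology has complex coefficients unless indicated. All $A_\infty$ categories are $\C$-linear, $\Z/2\Z$-graded and cohomologically unital.

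\section{Algebraic preliminaries}\label{sec:alg}

\subsection{Functors}
We refer to \cite{Sei} for $A_\infty$ categories. For functors $\Phi,\Phi'\colon\A\to\D$, the cohomology of the complex of natural transformations is
\[
\Hom^*(\Phi,\Phi')=HH^*\bigl(\A,\D(\Phi-,\Phi'-)\bigr).
\]
It does not change when both categories are replaced by their envelopes. If $\D$ is split-closed and pretriangulated, the functors $\A\to\D$ form an idempotent complete triangulated category. There is a natural algebra map $HH^*(\A)\to\End^*(\Phi)$ with graded central image.

\begin{lemma}\label{adj}
Let $\Phi\colon\mathcal C\to\D$ and $\Phi'\colon\D\to\mathcal C$ be $A_\infty$ functors. Let $\eta\colon\id\to\Phi'\Phi$ be a natural transformation which induces the unit of an adjunction on cohomology. For a full subcategory $\iota\colon\A\to\mathcal C$, the map $\alpha\mapsto\Phi'(\alpha)\circ\eta$ is an isomorphism
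\[
\End^*(\Phi\iota)\cong\Hom^*(\iota,\Phi'\Phi\iota).
\]
It takes the image of $h\in HH^*(\A)$ to $\eta\circ h$.
\end{lemma}

\begin{proof}
The map is induced by the morphism of $\A$-bimodules $\D(\Phi-,\Phi-)\to\mathcal C(-,\Phi'\Phi-)$ which applies $\Phi'$ and composes with $\eta$. This morphism is a quasi-isomorphism by assumption. The last claim is the naturality of $\eta$.
\end{proof}

\subsection{Weyl groups}\label{weyl}
Let $H$ be a Weyl group acting on the sum of its reflection representation and a trivial representation. Let $R$ be the completed local ring at the origin, and set $S:=R^H$. We use three classical facts.
\begin{itemize}
\item[(W1)] $S$ is a power series ring, and $R$ is a free $S$-module of rank $|H|$ (Chevalley).
\item[(W2)] The $H$-invariant differential forms over $R$ are the differential forms over $S$ \cite{Sol}.
\item[(W3)] The bimodule $R\otimes_SR$ has a finite filtration whose quotients are the graph bimodules $R_w$, one for each $w\in H$.
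\end{itemize}
Here $R_w$ is $R$ with its right action twisted by $w$. The filtration in (W3) is the completed Bruhat filtration on the torus-equivariant cohomology of the flag variety; cf.\ \cite{Soe}.

The stabilizer $W_p$ of a point $p\in\ft$ is the Weyl group of the centralizer of $p$. So these facts apply to $W_p$ acting on the completion of $\ft$ at $p$.

\section{Floer theory}\label{sec:floer}

\subsection{Quilted Floer theory}\label{quilts}
Symplectic manifolds in this subsection are closed, simply connected and monotone, all with the same monotonicity constant. Each manifold $M$ carries a background class $b_M\in H^2(M;\Z/2\Z)$. The quantum cohomology $QH^*(M)$ is twisted by this class, and the Novikov variable is set to $1$.

A \emph{brane} is a closed connected oriented monotone Lagrangian submanifold, with a relative spin structure for $b_M$ and a rank one $\C$-local system. Its \emph{curvature} is the weighted count of Maslov index $2$ discs through a point. Branes form the monotone Fukaya category $\F(M)$ \cite{She}. Morphism spaces between objects of different curvatures are zero by definition.

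A \emph{correspondence} from $M_0$ to $M_1$ is a brane in $M_0^-\times M_1$, where $M_0^-$ has background class $b_{M_0}+w_2(M_0)$. With this convention, taken from \cite{Fuk}, the diagonal $\Delta_M$ is a correspondence from $M$ to itself. Finite sequences of correspondences from $M_0$ to $M_1$ are the objects of an $A_\infty$ category $\F^\#(M_0,M_1)$. The curvature of a sequence is the sum of the curvatures of its terms. The \emph{quilted Fukaya category} is $\F^\#(M):=\F^\#(\mathrm{pt},M)$. Sequences of length one give full embeddings $\F(M)\subset\F^\#(M)$ and $\F(M_0^-\times M_1)\subset\F^\#(M_0,M_1)$. We write $P\#P'$ for the sequence $P$ followed by $P'$.

\begin{theorem}[\cite{WW1,WW2,WW3,MWW}]\label{ww}
\begin{enumerate}
\item The cohomology categories of the $\F^\#(M_0,M_1)$ form a $2$-category under concatenation. The diagonal is a unit, and $HF(\Delta_M,\Delta_M)=QH^*(M)$. Quilted surfaces define operations which are invariant under deformation and compatible with gluing. In particular, the transposed sequence $P^t$, suitably shifted, is right adjoint to $P$. Up to shift it is also left adjoint.
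\item There is an $A_\infty$ functor
\[
\F^\#(M_0,M_1)\to\operatorname{Fun}\bigl(\F^\#(M_0),\F^\#(M_1)\bigr),\qquad P\mapsto\Phi_P,
\]
with $\Phi_P(E)=E\#P$. There are quasi-isomorphisms $\Phi_{\Delta}\cong\id$ and $\Phi_{P\#P'}\cong\Phi_{P'}\Phi_P$. On cohomology these induce the structure in $(1)$.
\item These constructions are independent of perturbation data up to quasi-isomorphism, and hence natural under symplectomorphisms. Hamiltonian isotopic branes are isomorphic. Reversing the orientation of a brane is the shift.
\end{enumerate}
\end{theorem}

Orientations are treated in \cite{WW4}. Local systems only weight the counts, and Maslov index $2$ discs only contribute the scalar curvature. The theory is used in this form in \cite{EL}.

For a correspondence $P$ from $M_0$ to $M_1$, horizontal composition gives the closed--open maps $\CO\colon QH^*(M_i)\to HF(P,P)$. For $a\in HF(P,P)$, the two adjunctions give a composite, with shifts suppressed,
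\begin{equation}\label{trace}
\tr(a)\colon\ \Delta_{M_1}\longrightarrow P^t\#P\xrightarrow{\,1\#a\,}P^t\#P\longrightarrow\Delta_{M_1}.
\end{equation}
The map $\tr\colon HF(P,P)\to QH^*(M_1)$ is dual to $\CO$ for the two Poincar\'e pairings. Indeed, both pairings of $a$ with a class on $M_1$ are given by the sphere with one circular seam labelled by $P$.

The next lemma follows the treatment of resolutions of the diagonal in \cite{AS}.

\begin{lemma}\label{diagonal}
Let $\iota\colon\A\to\F^\#(M)$ be the inclusion of a full subcategory of branes. Suppose that $\Delta_M$ is split-generated by the products $L^t\times L'$ with $L,L'\in\A$.
\begin{enumerate}
\item $\A$ split-generates $\F^\#(M)$.
\item For every $Q\in\F^\#(M,M)$ of curvature zero, the map $HF(\Delta_M,Q)\to\Hom^*(\iota,\Phi_Q\iota)$ is an isomorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
The diagonal has curvature zero, so we only need products $P=L^t\times L'$ in which $L$ and $L'$ have the same curvature $c$. A seam labelled by a product amounts to two boundary components. Hence, for $E,E'\in\F^\#(M)$ of equal curvature,
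\begin{equation}\label{kunneth}
CF(E',E\#P)=CF(L,E)\otimes CF(E',L'),\qquad HF(P,Q)=HF(L',L\#Q).
\end{equation}
If the curvature of $E$ differs from $c$, the differentials of the two tensor factors square to nonzero scalars, and the product is acyclic. Let $u=1\otimes1\in HF(L',L\#P)$.

By \eqref{kunneth} and the Yoneda lemma, $u$ induces an isomorphism $HF(L,E)\otimes L'\cong E\#P$. Thus the $A_\infty$ functor $P\mapsto\Phi_P(E)$ takes the products into $D^\pi\A$. It takes $\Delta_M$ to $E$, which proves (1).

For (2), consider the $A_\infty$ functor sending $P$ to the $\A$-bimodule $\B_P:=\hom(-,\Phi_P-)$. For $P=L^t\times L'$, the class $u$ defines a map from the representable bimodule $\hom(L,-)\otimes\hom(-,L')$ to $\B_P$. This map is a quasi-isomorphism by \eqref{kunneth}. So evaluation at $u$ identifies $\Hom^*(\B_P,\B_Q)$ with $HF(L',L\#Q)$. The composite
\[
HF(P,Q)\to\Hom^*(\B_P,\B_Q)\to HF(L',L\#Q)
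\]
is $a\mapsto(1\#a)\circ u$. Its quilt deforms to the trivial one, so it is the second identification in \eqref{kunneth}. Hence the first arrow is an isomorphism for products. This property passes to cones and summands, and therefore holds for $P=\Delta_M$. Finally, $\B_{\Delta_M}$ is the diagonal bimodule.
\end{proof}

\subsection{The abelian quotient}\label{toric}
Let $V=\C^n$ be a unitary representation of $K$, with coordinates $z_i$ of $T$-weights $\chi_i$. Set $\theta:=\sum_i\chi_i=\det V$. Normalize the moment map $\mu$ of $K$ so that its $T$-component is
\[
\mu_T(z)=\sum_i(|z_i|^2-1)\chi_i .
\]
The hypothesis of Theorem \ref{intro} takes the following form. It is in force from now on.

\begin{assumption}\label{ass}
The map $\mu_T$ is proper, $T$ acts freely on $\mu_T^{-1}(0)$, and $Z:=\mu^{-1}(0)$ is nonempty.
\end{assumption}

Every element of $K$ is conjugate into $T$, so $K$ acts freely on $Z$. Set
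\[
X:=\mu_T^{-1}(0)/T,\qquad Y:=Z/K=V\git G.
\]
Characters of $T$ and $K$ give cohomology classes on $X$ and $Y$, which we denote by the same letters. On both manifolds the first Chern class is $\theta$, and the K\"ahler class is the same positive multiple of $\theta$. So $X$ and $Y$ are Fano, hence simply connected, and they have the same monotonicity constant. We take the background classes
\[
b_Y:=0,\qquad b_X:=2\rho\bmod2 .
\]
The class $b_X$ is $W$-invariant.

The mirror of $X$ is
\[
\check X:=\Bigl\{x\in(\C^*)^n\ \Bigm|\ \prod_ix_i^{\langle\chi_i,k\rangle}=(-1)^{\langle2\rho,k\rangle}\text{ for all }k\in N\Bigr\},\qquad f:=\sum_ix_i .
\]
To explain this, orient the monotone fiber $\Lag:=\{|z_1|=\dots=|z_n|=1\}/T$. Through each point it bounds one Maslov index $2$ disc $\beta_i$ for each toric divisor $D_i=\{z_i=0\}$ \cite{ChO}. A brane structure assigns to $\beta_i$ its signed holonomy $x_i$. The class $\sum_i\langle\chi_i,k\rangle\beta_i$ is the sphere class given by $k$, and it is counted with the sign $(-1)^{b_X(k)}$. Thus $\check X$ parametrizes the brane structures on $\Lag$, and $f$ is the curvature. As usual, a change of spin structure is identified with a twist of the local system by signs.

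Some $D_i$ may be empty. The corresponding inequality is then strict on the reflexive moment polytope, so its integral normal vector is zero and $x_i$ is constant on $\check X$. Such indices only add a constant to $f$. We omit them when speaking of discs and divisors.

By Lagrange multipliers, the critical equations of $f$ say that $x_i=\chi_i(p)$ for a unique $p\in\ft$. So the critical scheme of $f$ is
\begin{equation}\label{crit}
C:=\Bigl\{p\in\ft\ \Bigm|\ \chi_i(p)\ne0\text{ for all }i,\ \ \prod_i\chi_i(p)^{\langle\chi_i,k\rangle}=(-1)^{\langle2\rho,k\rangle}\text{ for all }k\in N\Bigr\}.
\end{equation}
Let $\Lag_p$ be the brane given by $p\in C$, and let $\A_p$ be the full subcategory with this one object. Let $\A$ be the full subcategory of all the $\Lag_p$.

\begin{theorem}[Toric mirror symmetry]\label{torichms}
\begin{enumerate}
\item \cite{Bat,FOOO} The scheme $C$ is finite, and $D_i\mapsto x_i$ is an isomorphism $QH^*(X)\cong\mathcal O(C)$. The idempotent $\varepsilon_p$ of $p\in C$ acts on $\Lag_{p'}$ by $\delta_{pp'}$.
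\item \cite{CHL,Smi} The Floer complex with the tautological family of brane structures on $\Lag$ defines a quasi-equivalence
\[
\LM_p\colon D^\pi\A_p\to\mf\bigl(\hat{\mathcal O}_{\check X,p},\,f-f(p)\bigr).
\]
\item \cite{EL} The Fukaya category of a toric Fano manifold is split-generated by the brane structures on its monotone fiber. Applied to $X^-\times X$, this shows that $\Delta_X$ is split-generated by the products $\Lag_p^t\times\Lag_{p'}$.
\end{enumerate}
\end{theorem}

These results are usually stated with trivial background class. A background class multiplies the count of each curve by a sign depending only on its homology class, and the proofs are unaffected. By (1), $\A$ is the orthogonal sum of the $\A_p$.

For each weight, order the coordinates of that weight. Then $w\in W$ determines a permutation matrix $\sigma_w$ which preserves these orders and satisfies $\chi_{\sigma_w(i)}=w\chi_i$. This gives actions of $W$ on $X$ and $\check X$. They preserve $\Lag$ and $f$, and $\sigma_w\Lag_p$ is $\Lag_{wp}$ up to shift. The determinant of $\sigma_w$ on $H_1(\Lag;\Z)=\Z^n/N$ is $\det\sigma_w\det w$. Hence $\sigma_w$ takes the tautological family of branes to itself, with the base moved by $\sigma_w$ and the orientation multiplied by this sign. By naturality of Floer complexes,
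\begin{equation}\label{lmequiv}
\LM_p\circ\sigma_w\cong(\sigma_w\circ\LM_p)\{\det\sigma_w\det w\}\qquad(w\in W_p).
\end{equation}

\subsection{The abelianization correspondence}
Set $\Gamma:=Z/T$. It is a submanifold of $X$, and $q\colon\Gamma\to Y$ is a bundle of flag manifolds $T\backslash K$. The restriction of $\omega_X$ to $\Gamma$ equals $q^*\omega_Y$. A dimension count then shows that $\Gamma$ is Lagrangian in $X^-\times Y$.

\begin{proposition}\label{gamma}
\begin{enumerate}
\item $\Gamma$ is a correspondence from $X$ to $Y$. Its brane structure is unique up to shift.
\item $(\sigma_w\times\id)\Gamma\cong\Gamma\{\det w\}$ for $w\in W$.
\item $HF(\Gamma,\Gamma)$ is even and has dimension $|W|\dim H^*(Y)$. The map $\CO\colon QH^*(X)\to HF(\Gamma,\Gamma)$ is surjective.
\item The map $\CO\colon QH^*(Y)\to HF(\Gamma,\Gamma)$ is injective. Its image is $\CO(QH^*(X)^W)$.
\end{enumerate}
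\end{proposition}

\begin{proof}
(1) The base and the fiber of $q$ are simply connected, and so is $\Gamma$. Therefore $\Gamma$ is orientable. It is monotone, because all relative classes come from spheres. The vertical tangent bundle is the sum of the line bundles of the positive roots. Hence
\[
w_2(\Gamma)=\theta+2\rho=(w_2(X)+b_X)|_\Gamma\pmod2,
\]
and a relative spin structure exists. It is unique and local systems are trivial, again by simple connectivity.

(2) Lift $w$ to an element $n_w$ of the normalizer of $T$ in $K$. This element acts on $X$ and preserves $\Gamma$. It covers the identity of $Y$, and has degree $\det w$ on the fibers of $q$. The matrix $\sigma_wn_w^{-1}$ lies in the centralizer of $T$ in $U(n)$. That group is connected and acts on $X$ by Hamiltonian diffeomorphisms. Now apply (1) and Theorem \ref{ww}(3).

(3) By the Leray--Hirsch theorem,
\[
H^*(\Gamma)=H^*(Y)\otimes_{\C[\ft]^W}\C[\ft].
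\]
The Kirwan map $\C[\ft]^W\to H^*(Y)$ is surjective \cite{Kir,ES}. So $H^*(\Gamma)$ is a quotient of $\C[\ft]$. It is even, it has the stated dimension, and $H^*(X)\to H^*(\Gamma)$ is surjective. Also $q^*$ identifies $H^*(Y)$ with $H^*(\Gamma)^W$.

Compute $HF(\Gamma,\Gamma)$ with the pearl complex, filtered by Morse index \cite{BC}. The resulting spectral sequence starts at $H^*(\Gamma)$ and has odd differentials, so it degenerates. The maps $\CO$ respect the filtrations by degree, and their associated graded maps are the restrictions of cohomology classes to $\Gamma$. This proves (3) and the injectivity in (4).

(4) By (2), each $\sigma_w\times\id$ induces an automorphism of $HF(\Gamma,\Gamma)$. Under $\CO$ it is compatible with the action of $\sigma_w$ on $QH^*(X)$ and with the identity of $QH^*(Y)$. Hence $HF(\Gamma,\Gamma)$ is a quotient of the $W$-representation $QH^*(X)$, and its associated graded is $H^*(\Gamma)$. Its invariant part has dimension $\dim H^*(Y)$ and contains $\CO(QH^*(Y))$. So these two spaces are equal.
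\end{proof}

Write $\Phi:=\Phi_\Gamma\colon\F^\#(X)\to\F^\#(Y)$.

\begin{proposition}\label{functor}
\begin{enumerate}
\item The map $HH^*(\A)\to\End^*(\Phi|_\A)$ is surjective, and its target has dimension $|W|\dim H^*(Y)$.
\item $\Phi\circ\sigma_w\cong\Phi\{\det w\}$ for $w\in W$.
\item $HF(\Phi\Lag_p,\Phi\Lag_{p'})=0$ if $p$ and $p'$ lie in different $W$-orbits.
\item The objects $\Phi\Lag_p$ split-generate $\F^\#(Y)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $\eta\in HF(\Delta_X,\Gamma\#\Gamma^t)$ be the unit of the adjunction, and let $\iota$ be the inclusion of $\A$. We have isomorphisms
\[
HF(\Gamma,\Gamma)\cong HF(\Delta_X,\Gamma\#\Gamma^t)\cong\Hom^*(\iota,\Phi_{\Gamma^t}\Phi\iota)\cong\End^*(\Phi\iota).
\]
The first is the adjunction. The second is Lemma \ref{diagonal}(2), which applies by Theorem \ref{torichms}(3). The third is Lemma \ref{adj}.

A class $a\in QH^*(X)=HF(\Delta_X,\Delta_X)$ defines a class $h_a\in HH^*(\A)$ by Theorem \ref{ww}(2). The three isomorphisms take $\CO(a)$ successively to $\eta\circ a$, to $\eta\circ h_a$, and to the image of $h_a$. The claim now follows from Proposition \ref{gamma}(3).

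(2) Let $P$ be the graph of $\sigma_w$. Transporting $\Phi_\Delta\cong\id$ by $\sigma_w$ on the target gives $\Phi_P\cong\sigma_w$. Transporting $\Delta\#\Gamma\cong\Gamma$ by $\sigma_w$ on the source gives $P\#\Gamma\cong(\sigma_w^{-1}\times\id)\Gamma$. Hence $\Phi\circ\sigma_w\cong\Phi_{P\#\Gamma}\cong\Phi\{\det w\}$ by Proposition \ref{gamma}(2).

(3) Let $\varepsilon\in QH^*(X)^W$ be the sum of the idempotents of the points in the orbit of $p$. By Proposition \ref{gamma}(4), there is $y\in QH^*(Y)$ with $\CO(y)=\CO(\varepsilon)$ in $HF(\Gamma,\Gamma)$. Then $y$ acts as $1$ on $\Lag_p\#\Gamma$ and as $0$ on $\Lag_{p'}\#\Gamma$. The action of $QH^*(Y)$ commutes with all morphisms, which proves the claim.

(4) The map $\tr\colon HF(\Gamma,\Gamma)\to QH^*(Y)$ is dual to an injective map, so it is surjective. Choose $a$ with $\tr(a)=1$. Then \eqref{trace} shows that every $E\in\F^\#(Y)$ is a retract of a shift of $E\#\Gamma^t\#\Gamma=\Phi(E\#\Gamma^t)$. The object $E\#\Gamma^t$ is split-generated by $\A$, by Lemma \ref{diagonal}(1).
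\end{proof}

\section{Matrix factorizations}\label{sec:mf}

\subsection{Preliminaries on matrix factorizations}
Let $S$ be a formal power series ring over $\C$. Let $h$ be an element of its maximal ideal whose Jacobian ring $\Jac(S,h)$ is finite-dimensional. We write $\mf(S,h)$ for the dg-category of finite rank matrix factorizations of $h$. It is zero exactly when $\Jac(S,h)=0$. We use the following results.
\begin{itemize}
\item[(M1)] $\mf(S,h)$ is split-closed, and the stabilized residue field split-generates it \cite{Dyc}.
\item[(M2)] The category of perfect bimodules over $\mf(S,h)$ is $\mf(S\hat\otimes S,h\otimes1-1\otimes h)$, and it contains the diagonal bimodule. Multiplication by functions gives an isomorphism $\Jac(S,h)\cong HH^*(\mf(S,h))$. In particular the latter is even \cite{Dyc}.
\item[(M3)] Every nonzero object of $\mf(S,h)$ is a split-generator. This is the case of an isolated singularity in Takahashi's classification of thick subcategories \cite{Tak}.
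\end{itemize}

\begin{lemma}\label{ff}
Let $\Psi\colon\mf(S,h)\to\D$ be an $A_\infty$ functor. If $\Jac(S,h)\to\End^*(\Psi)$ is an isomorphism, then $\Psi$ is cohomologically fully faithful.
\end{lemma}

\begin{proof}
We may assume that $\mf(S,h)\ne0$. Let $\Delta$ be the diagonal bimodule, and let $E$ be the cone of the map $\Delta\to\D(\Psi-,\Psi-)$ given by $\Psi$. By (M2) and the hypothesis, $\Hom^*(\Delta,E)=0$. The function $h\otimes1-1\otimes h$ has an isolated singularity. So $\Delta$ split-generates the perfect bimodules, by (M2) and (M3). Hence $E$ is orthogonal to all representable bimodules, and is acyclic.
\end{proof}

\subsection{Descent along a Weyl group}
Let $H$ and $S=R^H$ be as in \S\ref{weyl}. Let $h$ be an element of the maximal ideal of $S$ such that $\Jac(R,h)$ and $\Jac(S,h)$ are finite-dimensional. Each $w\in H$ acts on $\mf(R,h)$. Extension and restriction of scalars are adjoint dg-functors
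\[
\pi^*\colon\mf(S,h)\to\mf(R,h),\qquad\pi_*\colon\mf(R,h)\to\mf(S,h).
\]

\begin{proposition}\label{descent}
Let $\D$ be split-closed and pretriangulated. Let $\Xi\colon\mf(R,h)\to\D$ be an $A_\infty$ functor such that
\begin{itemize}
\item[(a)] $\Jac(R,h)\to\End^*(\Xi)$ is surjective, and
\item[(b)] $\Xi\circ w\cong\Xi$ for all $w\in H$.
\end{itemize}
Then there is a functor $\Psi\colon\mf(S,h)\to\D$ with $\Psi\pi_*\cong\Xi$. Moreover,
\begin{equation}\label{ineq}
\dim\End^*(\Xi)\le|H|\dim\Jac(S,h).
\end{equation}
If equality holds, then $\Psi$ is cohomologically fully faithful.
\end{proposition}

\begin{proof}
If $\Xi=0$, take $\Psi=0$. Otherwise $\End^*(\Xi)$ is an even finite-dimensional local algebra, by (a). Set $\Theta:=\Xi\pi^*$.

The functor $\pi^*\pi_*$ is the tensor product with the bimodule $R\otimes_SR$. By (W3) it is an iterated extension of the functors $w\in H$. By (b), $\Theta\pi_*$ is then an iterated extension of $|H|$ copies of $\Xi$. The connecting morphisms are odd and $\End^*(\Xi)$ is even, so each extension splits. Thus
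\begin{equation}\label{split}
\Theta\pi_*\cong\Xi^{\oplus|H|}.
\end{equation}
In particular $\Theta\ne0$.

The adjunction between $\pi^*$ and $\pi_*$ gives
\begin{equation}\label{preadj}
\Hom^*(\Psi'\pi_*,\Xi')\cong\Hom^*(\Psi',\Xi'\pi^*)
\end{equation}
for any functors $\Psi'$ on $\mf(S,h)$ and $\Xi'$ on $\mf(R,h)$ with values in $\D$. Hence $\End^*(\Theta)\cong\Hom^*(\Theta\pi_*,\Xi)$, which is even and finite-dimensional by \eqref{split}. A primitive idempotent of this algebra defines a nonzero summand $\Psi$ of $\Theta$ with local endomorphism algebra.

We next compute the endomorphisms of $\Psi\pi_*$. The ring $R$ acts centrally on $\mf(R,h)$, so there is an algebra map
\begin{equation}\label{basechange}
\End^*(\Psi)\otimes_SR\longrightarrow\End^*(\Psi\pi_*).
\end{equation}
By \eqref{preadj}, its target is $\Hom^*(\Psi,\Psi\pi_*\pi^*)$. An $S$-basis $\{r_j\}$ of $R$ decomposes $\pi_*\pi^*=R\otimes_S-$ into $|H|$ copies of the identity. Under these identifications, \eqref{basechange} sends $\alpha\otimes r_j$ to $\alpha$ followed by the inclusion of the $j$-th copy. So \eqref{basechange} is an isomorphism.

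The source of \eqref{basechange} is local. Indeed, the maximal ideal of $R$ generates a nilpotent ideal in it, and the quotient is $\End^*(\Psi)\otimes_S\C$, which is local. Thus $\Psi\pi_*$ is nonzero and indecomposable. It is a summand of $\Xi^{\oplus|H|}$ by \eqref{split}. Since projective modules over the local ring $\End^*(\Xi)$ are free, we obtain $\Psi\pi_*\cong\Xi$.

We now have an isomorphism of $R$-algebras $\End^*(\Psi)\otimes_SR\cong\End^*(\Xi)$. By (a) and the faithful flatness of $R$ over $S$, the map $S\to\End^*(\Psi)$ is surjective. It factors through $\Jac(S,h)$, which gives \eqref{ineq}. In the case of equality, $\Jac(S,h)\to\End^*(\Psi)$ is an isomorphism, and Lemma \ref{ff} applies.
\end{proof}

\subsection{The category of branes for $F$}
The branches of \eqref{witten} differ by characters of $T$ multiplied by $2\pi\sqrt{-1}$. Some branch is critical at $p\in\ft$ exactly when $p\in C$. The Taylor expansion of that branch, without its constant term, is
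\[
\hat F_p(\lambda):=\sum_i\Bigl(\chi_i(\lambda)-\chi_i(p)-\chi_i(\lambda)\log\frac{\chi_i(\lambda)}{\chi_i(p)}\Bigr)\ \in R_p:=\hat{\mathcal O}_{\ft,p}.
\]
This series is $W_p$-invariant. So it belongs to $S_p:=R_p^{W_p}$, which is the completed local ring of $\ft/W$ at the image of $p$. Its Jacobian rings over $R_p$ and over $S_p$ are finite-dimensional (Appendix A).

Following \cite{FS}, we define the category of branes of a multivalued potential as a product of local categories.

\begin{definition}\label{def:br}
Introduce variables $y=(y_1,\dots,y_n)$ and put $h_p:=\hat F_p+y_1^2+\dots+y_n^2$. We set
\[
\br(F):=\prod_{p\in C/W}\mf\bigl(S_p[[y]],h_p\bigr).
\]
\end{definition}

The variables $y_i$ are what remains of the eliminated variables $x_i$. By Kn\"orrer periodicity \cite{Kno}, only the parity of $n$ matters. The factor indexed by $p$ is nonzero exactly when the image of $p$ is a critical point of $\hat F_p$ on $\ft/W$.

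\section{Homological mirror symmetry}\label{sec:hms}

\subsection{The main theorem}
Let $W_p$ act on $R_p[[y]]$ through $R_p$, fixing the $y_i$. Proposition \ref{knorrer} in Appendix B gives a quasi-equivalence
\[
\mathcal K_p\colon\mf\bigl(\hat{\mathcal O}_{\check X,p},f-f(p)\bigr)\to\mf\bigl(R_p[[y]],h_p\bigr)
\]
with $\mathcal K_p\circ\sigma_w\cong(w\circ\mathcal K_p)\{\det\sigma_w\}$. Put $\mathcal E_p:=\mathcal K_p\circ\LM_p$. Together with \eqref{lmequiv}, we obtain
\begin{equation}\label{parity}
\mathcal E_p\circ\sigma_w\cong(w\circ\mathcal E_p)\{\det w\}\qquad(w\in W_p).
\end{equation}

\begin{theorem}[Homological mirror symmetry for $V\git G$]\label{main}
Under Assumption \ref{ass}, there is a quasi-equivalence
\[
\Psi\colon\br(F)\to D^\pi\F^\#(Y).
\]
The image of the factor indexed by $p$ is split-generated by $\Lag_p\#\Gamma$. The composite of $\Psi$ with $\pi_*\circ\mathcal E_p$ is isomorphic to the restriction of $\Phi_\Gamma$ to $D^\pi\A_p$.
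\end{theorem}

\begin{proof}
For $p\in C$, set
\[
\Xi_p:=\Phi\circ\mathcal E_p^{-1}\colon\mf\bigl(R_p[[y]],h_p\bigr)\to D^\pi\F^\#(Y).
\]
We check the hypotheses of Proposition \ref{descent} with $H=W_p$. Since $\A$ is the orthogonal sum of the $\A_p$, we have $\End^*(\Phi|_\A)=\bigoplus_p\End^*(\Xi_p)$, and $HH^*(\A)$ decomposes in the same way. So (a) follows from Proposition \ref{functor}(1) and (M2). For (b), the shift in \eqref{parity} cancels the shift in Proposition \ref{functor}(2).

We obtain functors $\Psi_p$ on $\mf(S_p[[y]],h_p)$ with $\Psi_p\pi_*\cong\Xi_p$. The variables $y$ do not affect the Jacobian rings, so summing \eqref{ineq} gives
\begin{align*}
|W|\dim H^*(Y)=\sum_{p\in C}\dim\End^*(\Xi_p)
&\le\sum_{p\in C}|W_p|\dim\Jac(S_p,\hat F_p)\\
&=|W|\sum_{p\in C/W}\dim\Jac(S_p,\hat F_p).
\end{align*}
The first equality is Proposition \ref{functor}(1). By Theorem \ref{jacobian}, the last expression also equals $|W|\dim H^*(Y)$. Hence equality holds in \eqref{ineq} for every $p$, and every $\Psi_p$ is cohomologically fully faithful.

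The object $\mathcal E_p(\Lag_p)$ split-generates $\mf(R_p[[y]],h_p)$. The functor $\pi_*$ takes the stabilized residue field to the stabilized residue field. So, by (M1), $\pi_*\mathcal E_p(\Lag_p)$ split-generates $\mf(S_p[[y]],h_p)$. The latter category is split-closed. Therefore the essential image of $\Psi_p$ is the subcategory split-generated by $\Phi(\Lag_p)=\Lag_p\#\Gamma$.

By Proposition \ref{functor}(2), this subcategory depends only on the orbit of $p$. Choose one point in each orbit, and let $\Psi$ be the sum of the corresponding functors $\Psi_p$. Their images are mutually orthogonal by Proposition \ref{functor}(3), and together they split-generate by Proposition \ref{functor}(4). Hence $\Psi$ is a quasi-equivalence.
\end{proof}

The theorem has consequences which do not mention correspondences. Let $\Sigma\subset Y$ be the compact set of points having a representative $z\in Z$ with $|z_i|=1$ for all $i$.

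\begin{corollary}\label{ordinary}
\begin{enumerate}
\item There is a cohomologically fully faithful $A_\infty$ functor $\F(Y)\to\br(F)$. It identifies $D^\pi\F(Y)$ with the product of those factors in which some brane has a nonzero component. Any such component split-generates its factor.
\item The set $\Sigma$ is nonempty. No Hamiltonian diffeomorphism displaces $\Sigma$ from itself, or from a brane $L$ with $HF(L,L)\ne0$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (1) follows from Theorem \ref{main} and (M3).

For (2), Theorem \ref{jacobian} shows that some factor of $\br(F)$ is nonzero. So some $\Lag_p\#\Gamma$ has nonzero Floer cohomology with itself. By generation, a nonzero brane $L$ has nonzero Floer cohomology with some $\Lag_p\#\Gamma$. These groups do not change when the second argument is moved by a Hamiltonian diffeomorphism $\phi$ of $Y$. The set $\Sigma$ equals $q(\Lag\cap\Gamma)$. So the two Floer complexes would have no generators if $\Sigma\cap\phi(\Sigma)$, respectively $\Sigma\cap\phi(L)$, were empty.
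\end{proof}

\subsection{Examples}\label{examples}
Let $Q$ be a quiver without oriented cycles and $d=(d_a)$ a dimension vector. Take
\[
V=\bigoplus_{a\to b}\Hom(\C^{d_a},\C^{d_b}),\qquad K=\Bigl(\prod_aU(d_a)\Bigr)\Big/U(1).
\]
The character $\theta=\det V$ is the canonical stability condition. We regard it as a linear form on dimension vectors, with $\theta(d)=0$. It is called \emph{coprime} if $\theta(e)\ne0$ for every dimension vector $e\le d$ other than $0$ and $d$. The quotient $Y$ is then a Fano moduli space of stable representations; cf.\ \cite{FRS}.

\begin{corollary}
If $\theta$ is coprime and $Y$ is nonempty, then $D^\pi\F^\#(Y)\simeq\br(F)$.
\end{corollary}

\begin{proof}
We verify Assumption \ref{ass}. Since $Q$ has no oriented cycles, the weights lie in an open half-space, and $\mu_T$ is proper.

For $z\in\mu_T^{-1}(0)$, form a graph whose vertices are the basis vectors of the spaces $\C^{d_a}$ and whose edges are the nonzero matrix entries of $z$. Let $e$ be the dimension vector of a connected component. Pairing $\mu_T(z)=0$ with the cocharacter which rotates this component gives $\theta(e)=0$. Hence the graph is connected, and the stabilizer of $z$ in $T$ is trivial.
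\end{proof}

This includes the Kronecker moduli spaces with coprime dimension vector. It also includes the moduli space of $m$ ordered points in $\mathbb P^{k-1}$ with the symmetric polarization, when $\gcd(m,k)=1$.

For $\mathrm{Gr}(k,m)$ we have $\ft=\C^k$, and $C$ is given by $\lambda_j^m=(-1)^{k-1}$. The Hessian of $\hat F_p$ on $\ft$ is diagonal and nondegenerate. If two coordinates of $p$ agree, the quadratic part of $\hat F_p$ has a nonzero linear term on $\ft/W$, and the factor vanishes. The remaining $\binom mk$ orbits are nondegenerate critical points. Each contributes the modules over a Clifford algebra.

\begin{remark}
In general the root hyperplanes cannot be discarded. Take the Kronecker quiver with three arrows and $d=(2,3)$. The weights are $b_j-a_i$, each with multiplicity $3$. The equations of $C$ are
\[
\prod_j(b_j-a_i)^3=-1,\qquad\prod_i(b_j-a_i)^3=1 .
\]
Let $\zeta$ be a primitive cube root of unity. Then $p=(0,0;-1,-\zeta,-\zeta^2)$ lies in $C$, and its stabilizer has order $2$. The coefficient of $(a_1-a_2)^2$ in $\hat F_p$ is a multiple of $\sum_jb_j(p)^{-1}=0$. So the image of $p$ is critical on $\ft/W$, and it contributes a nonzero factor to $D^\pi\F^\#(Y)$.
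\end{remark}

\section{Appendix A}
In this appendix we compute the dimension of the Jacobian ring of $F$ on $\ft/W$.

\begin{theorem}\label{jacobian}
The rings $\Jac(R_p,\hat F_p)$ and $\Jac(S_p,\hat F_p)$ are finite-dimensional, and
\[
\sum_{p\in C/W}\dim\Jac(S_p,\hat F_p)=\dim H^*(Y).
\]
\end{theorem}

\begin{proof}
For $k\in N$ we have
\[
\partial_k\hat F_p=-\sum_i\langle\chi_i,k\rangle\log\frac{\chi_i(\lambda)}{\chi_i(p)}.
\]
Near $p$, the equations \eqref{crit} therefore read $\exp(-\partial_k\hat F_p)=1$. They generate the Jacobian ideal of $\hat F_p$ in $R_p$. By Theorem \ref{torichms}(1), we get isomorphisms of $W$-representations
\[
H^*(X)\cong\mathcal O(C)=\bigoplus_{p\in C}\Jac(R_p,\hat F_p).
\]
In particular the summands are finite-dimensional.

Let $r=\dim\ft$. A constant volume form on $\ft$ transforms by the character $\det$. So the $\det$-isotypic part of $\Jac(R_p,\hat F_p)$ under $W_p$ is
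\[
\bigl(\Omega^r_{R_p}/d\hat F_p\wedge\Omega^{r-1}_{R_p}\bigr)^{W_p}
=\Omega^r_{S_p}/d\hat F_p\wedge\Omega^{r-1}_{S_p}\cong\Jac(S_p,\hat F_p).
\]
Here we used (W2) and the exactness of taking invariants. By Frobenius reciprocity, the sum in the theorem is the dimension of the $\det$-isotypic part of $H^*(X)$.

Let $e$ be the product of the positive roots. The ring $H^*(X)$ is a quotient of $\C[\ft]$, whose $\det$-isotypic part is $e\,\C[\ft]^W$. So the $\det$-isotypic part of $H^*(X)$ is
\[
e\,H^*(X)^W\cong H^*(X)^W/\operatorname{Ann}(e).
\]
The theorem of Ellingsrud--Str\o mme \cite{ES} and Martin \cite{Mar} states that the right-hand side is isomorphic to $H^*(Y)$.
\end{proof}

\section{Appendix B}
In this appendix we compare $f$ with $F$ near a point $p\in C$. As in \cite[Appendix B]{FS}, we pass through Givental's potential with the equivariant parameters as variables. What has to be added is the action of $W_p$.

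\begin{proposition}\label{knorrer}
There is a quasi-equivalence
\[
\mathcal K_p\colon\mf\bigl(\hat{\mathcal O}_{\check X,p},f-f(p)\bigr)\to\mf\bigl(R_p[[y]],h_p\bigr)
\]
such that $\mathcal K_p\circ\sigma_w\cong(w\circ\mathcal K_p)\{\det\sigma_w\}$ for all $w\in W_p$. Here $w$ acts trivially on $y$.
\end{proposition}

\begin{proof}
Write $x_i=\chi_i(p)e^{u_i}$. On the completion of $\C^n\times\ft$ at $(0,p)$, consider
\[
\mathbf F(u,\lambda):=a(u)-\sum_i\chi_i(\lambda)u_i,\qquad a(u):=\sum_i\chi_i(p)(e^{u_i}-1).
\]
This function is invariant under $W_p$, acting by $(\sigma_w,w)$. We put it into two normal forms.

Let $U'$ be the kernel of the surjection $\C^n\to\ft^\vee$, $u\mapsto\sum_iu_i\chi_i$. The completion of $U'$ is that of $\check X$ at $p$, and $a|_{U'}=f-f(p)$. Choose a $W_p$-invariant complement $U''\cong\ft^\vee$, and write $u=u'+u''$. Set
\[
g(u):=\int_0^1(da)_{u'+su''}\big|_{U''}\,ds\ \in\ft .
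\]
The map $g$ is equivariant, $g(0)=p$, and $a(u)-a(u')=\langle g(u),u''\rangle$. With $\xi:=g(u)-\lambda$, the functions $(u',u'',\xi)$ are equivariant coordinates, and
\[
\mathbf F=a(u')+\langle\xi,u''\rangle .
\]
The Koszul factorization of $\langle\xi,u''\rangle$ on the exterior algebra of $\ft$ is equivariant under even automorphisms. Tensoring with it is a quasi-equivalence from $\mf(\hat{\mathcal O}_{\check X,p},f-f(p))$ to the matrix factorizations of $\mathbf F$ \cite{Kno}. This equivalence commutes with $W_p$, without shift.

For the second normal form, put $v_i:=u_i-\log(\chi_i(\lambda)/\chi_i(p))$. Substitution gives
\[
\mathbf F=\hat F_p(\lambda)+\sum_i\chi_i(\lambda)\,(e^{v_i}-1-v_i).
\]
Fix a power series $\varphi(v)$ with $\varphi(v)^2=e^v-1-v$, and set $y_i:=\chi_i(\lambda)^{1/2}\varphi(v_i)$. We choose the branch of the square root so that it depends only on the number $\chi_i(p)$. Then $(\lambda,y)$ are coordinates in which $\mathbf F=h_p$, and $w\in W_p$ acts by $w$ on $\lambda$ and by $\sigma_w$ on $y$. This defines $\mathcal K_p$.

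It remains to show that $\sigma_w$, acting on $y$ alone, induces the shift $\{\det\sigma_w\}$. It suffices to treat a transposition. In orthogonal coordinates a transposition is a reflection $t\mapsto-t$, acting on a potential $h'+t^2$. The kernel of the identity functor is the diagonal kernel of $h'$ tensored with the factorization $(t-t',\,t+t')$. The kernel of the reflection is the same diagonal kernel tensored with $(t+t',\,t-t')$. Exchanging the two factors is the shift.
\end{proof}

\end{document}
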